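# Sparse Coarse Correlated Equilibria in Two-Player Games: Polylogarithmic Is Easy, Constant Is Hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** When no-regret learners interact for $T$ rounds, their average play is an approximate *coarse correlated equilibrium (CCE)* that is *$T$-sparse*, meaning a mixture of $T$ product distributions. In an $n\times n$ game at inverse-polynomial accuracy, sparsity $1$ (a Nash equilibrium) is PPAD-hard to attain, while sparsity $n$ is attained by linear programming. Essentially the whole range in between has been open. We show that the transition occurs at very small, but not constant, sparsity. First, we give a deterministic algorithm that computes an $O(\log^6(n/\epsilon))$-sparse $\epsilon$-CCE of any two-player game in time polynomial in the input and $1/\epsilon$. The best previous sparsity was $O(\min\{n,1/\epsilon\})$. Second, using the recently announced PCP theorem for PPAD, we prove that computing a $T$-sparse CCE of a two-player game to inverse-polynomial accuracy is PPAD-complete for every constant $T$. The lower bound extends to $T=(\log\log n)^{\Omega(1)}$ unless PPAD has quasipolynomial-time algorithms.

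## 1 Introduction

No-regret learning is the standard way to reach a coarse correlated equilibrium, and much effort has gone into reducing the number of rounds it takes. For two-player games with $n$ actions each, $O(\log n/\epsilon)$ rounds are now known to suffice for an $\epsilon$-CCE [DFG21, TZ26]. In every round the players randomize independently, so any weighted average of $T$ rounds is a mixture of $T$ product distributions. Hardness of computing such a *$T$-sparse* CCE therefore bounds the number of rounds of every efficient learning procedure, even one in which the players know the game and coordinate. This leads to the question we study.

> *How many product distributions must be mixed before an equilibrium of a two-player game can be computed efficiently?*

Anagnostides, Kalavasis and Sandholm [AKS24a] answered it for equilibria of near-optimal welfare: at inverse-polynomial accuracy, sparsity $n^{1-c}$ is NP-hard for every constant $c>0$. They singled out the problem without a welfare constraint as the main question left open, even for $T=2$. Chen, Daskalakis, Farina, Golowich and Platanos [CDF+26] recently proved hardness for *three* players, and gave a two-player algorithm with sparsity $O(1/\epsilon)$. For two players at inverse-polynomial accuracy, they list both $T=O(1)$ and $T=n^{o(1)}$ as open.

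### 1.1 Our results

We settle both cases, in opposite directions. Payoffs are rational and lie in $[0,1]$. As in [AKS24a, CDF+26], the weights of a mixture are arbitrary.

**Theorem 1.1.** *There is a deterministic algorithm that, given an $n\times n$ game with $n\ge2$ and $\epsilon\in(0,1/2]$, computes an $\epsilon$-CCE of sparsity*
$$O\big(\log n\cdot\log^2(n/\epsilon)\cdot\log^3(1/\epsilon)\big)$$
*in time polynomial in $1/\epsilon$ and the size of the game.*

For $\epsilon=1/\mathrm{poly}(n)$, this lowers the attainable sparsity from polynomial to $O(\log^6 n)$. The welfare constraint of [AKS24a] thus costs an exponential increase in sparsity, unless $\mathsf P=\mathsf{NP}$. The theorem also separates two players from three, where sparsity $\exp((\log n)^a)$ is intractable for every $a<1$ unless PPAD has quasipolynomial-time algorithms [CDF+26]. Our algorithm is centralized and uses non-uniform weights; it is not an uncoupled learning rule.

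Our second result shows that the sparsity cannot be made constant. It relies on the PCP theorem for PPAD (Theorem 2.1), which was conjectured in [BPR16] and whose proof appears in a recent preprint [Ope26]. The reduction itself is unconditional, and Theorem 1.1 does not use that result.

**Theorem 1.2.** *For all constants $T\ge1$ and $c>0$, computing a $T$-sparse $n^{-c}$-CCE of an $n\times n$ game is PPAD-complete.*

**Theorem 1.3.** *There is a constant $c>0$ such that, for every constant $b\in(0,1]$, no quasipolynomial-time algorithm computes a $(\log\log n)^c$-sparse $\exp(-(\log n)^b)$-CCE of every $n\times n$ game, unless all of PPAD can be solved in quasipolynomial time.*

Both lower bounds cover uniform mixtures, and hence ordinary no-regret learning.

**Technical approach: the algorithm.** We maintain the polytope of deviations that are still profitable against every distribution found so far. The main step is to refute *all* deviations in a ball of radius $1/\mathrm{polylog}(n/\epsilon)$ with only $O(\log(1/\epsilon))$ products. Centering the ball at the surviving point of maximum entropy then empties the polytope in polylogarithmically many steps. Inside a ball, every strategy consists of a large part lying below a known vector and a small arbitrary part. The only obstacle to linear programming is that welfare is quadratic. We show that each quadratic term can be paid for by correlating a few of these parts.

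**Technical approach: the lower bound.** Earlier reductions repeat a hard game so that a deviator can learn which component of the mixture is being played. For CCE they need a third player, since two players can sustain spurious equilibria by threats. In our game, each player announces a *belief* about the opponent's entire contingent plan, is committed to best respond to that belief, and is paid by the logarithmic scoring rule. A player's choice does not affect the object being predicted, so threats play no role. Averaging $T$ beliefs costs only $\log T$, which forces the beliefs in a typical component to be nearly correct. A merging argument in the style of Kalai and Lehrer [KL93] then produces an approximate Nash equilibrium of the hard game.

### 1.2 Further related work

Foster, Golowich and Kakade [FGK23] used sparse CCE to prove lower bounds for learning in Markov games, combining repetition with online density estimation. The method was carried to extensive-form games in [AKSZ24, PR24]. For normal-form games, [AKS24b] gave sum-of-squares lower bounds for sparse *correlated* equilibria.

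The closest work is [CDF+26]. Besides the results above, it proves that sparse correlated equilibria are hard with two players, also from PCP for PPAD. That proof uses deviations that depend on the recommendation, which a CCE does not allow. Our reduction shares its choice of source problem and its use of $O(\log T)$ repetitions. We also pass from a weighted sum of the two equilibrium gaps to the individual gaps as they do.

Other ingredients have precedents too. The side game in Section 4.2 is generalized matching pennies [DGP09]. Bundling many questions so that conditioning cannot bias them is the idea of fortification [Mos14]. Solving an auxiliary zero-sum game and then playing a high-welfare outcome resembles the folk-theorem algorithm of [LS05]. That slow progress toward a Nash equilibrium can be converted into negative regret was observed in [AFPS22].

## 2 Preliminaries

**Notation.** Logarithms are natural unless marked otherwise. We write $\mathrm{Ent}$, $\mathrm{KL}$ and $\mathrm{TV}$ for entropy, relative entropy and total variation distance. For a matrix $M$, let $M(u,v)=u^\top Mv$, and let $u\otimes v=uv^\top$. A *pair* is an element $z=(z_x,z_y)$ of $\mathbb R^n\times\mathbb R^n$, and $z^\otimes=z_x\otimes z_y$. A pair has *mass* $m$ if each of its two vectors sums to $m$. The set of nonnegative pairs of mass $1$ is $\mathcal Z$. Inequalities between pairs are coordinatewise.

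### 2.1 Two-player games and sparse equilibria

Players $x$ and $y$ have payoff matrices $R,C\in[0,1]^{n\times n}$, and $P=R+C$. A *product* is a matrix $u\otimes v$ with $u,v\ge0$. A distribution $\mu$ on $[n]\times[n]$ is *$T$-sparse* if it is a sum of at most $T$ products. Computing a sparse distribution means outputting such a decomposition.

Let $\mu_x,\mu_y$ be the vectors of row and column sums of $\mu$, and put
$$\mathrm{Gap}_x(\mu)=\max_{w\in\mathcal Z}R(w_x,\mu_y)-\langle R,\mu\rangle,\qquad \mathrm{Gap}_y(\mu)=\max_{w\in\mathcal Z}C(\mu_x,w_y)-\langle C,\mu\rangle .$$
Both gaps are convex in $\mu$ and may be negative. The distribution is an *$\epsilon$-CCE* if both are at most $\epsilon$. For any real matrix $\mu$ and $w\in\mathcal Z$, define
$$L(\mu,w)=R(w_x,\mu_y)+C(\mu_x,w_y)-\langle P,\mu\rangle .$$
This is linear in $\mu$ and affine in $w$, and $\max_wL(\mu,w)=\mathrm{Gap}_x(\mu)+\mathrm{Gap}_y(\mu)$.

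### 2.2 PCP for PPAD and polymatrix games

A Pure-Circuit instance has nodes taking values in $\{0,1,\bot\}$, each of which is the output of exactly one gate. A NAND gate has two inputs. Its output must be $0$ if both inputs are $1$, and must be $1$ if some input is $0$. A PURIFY gate has one input and two outputs. At least one output must lie in $\{0,1\}$, and both must equal the input if the input lies in $\{0,1\}$.

**Theorem 2.1** ([Ope26], in the equivalent form of [DFHM26, Theorem 2.2]). *For some constant $\delta_0>0$, it is PPAD-hard to satisfy all but a $\delta_0$ fraction of the gates of a Pure-Circuit instance in which every node is an input of exactly one gate.*

We use a standard reformulation. By a *polymatrix game* we mean a $3$-regular bipartite multigraph with sides $V_x,V_y$ of size $N$, in which each edge $e=(u,v)$ carries payoffs $r_e,c_e:\{0,1\}^2\to[0,1]$ for $u$ and $v$. These are extended bi-affinely to $[0,1]^2$. A *profile* $\xi$ gives each vertex a probability of playing $1$. The *regret* of a vertex is the most it can gain, summed over its edges, by changing its own probability. Let $\mathrm{reg}(\xi)$ be the sum of all regrets divided by $3N$.

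**Lemma 2.2.** *For some constant $\gamma\in(0,1)$, finding $\xi$ with $\mathrm{reg}(\xi)\le\gamma$ is PPAD-hard.*

*Proof.* For each of the $N$ nodes $i$ of the circuit, create $u_i\in V_x$ and $v_i\in V_y$. We specify each vertex's advantage of playing $1$ over $0$:

- For $v_i$, it is $\xi_{u_i}-\frac12$.
- If $i$ is the output of a NAND gate with inputs $j,j'$, then for $u_i$ it is $(\frac34-\xi_{v_j})+(\frac34-\xi_{v_{j'}})$.
- If $i,i'$ are the outputs of a PURIFY gate with input $j$, then for $u_i$ it is $\xi_{v_j}-\frac13$, and for $u_{i'}$ it is $\xi_{v_j}-\frac23$.

Edge payoffs in $[0,1]$ realize these advantages with degree at most $3$. Adding edges with zero payoffs makes the graph regular.

Give node $i$ the value $0$ if $\xi_{v_i}\le0.1$, the value $1$ if $\xi_{v_i}\ge0.9$, and $\bot$ otherwise. A vertex whose advantage is at least $1/6$ in absolute value, and whose regret is at most $1/60$, plays its preferred bit with probability at least $0.9$. Hence a gate is satisfied whenever $u_i$ and $v_i$ have regret at most $1/60$ for each of its outputs $i$. At most $180\gamma N$ vertices have larger regret, and there are at least $N/2$ gates. So $\gamma=\delta_0/360$ suffices. ∎

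## 3 Computing CCE of polylogarithmic sparsity

This section proves Theorem 1.1. We may assume that $1/\epsilon$ is an integer. Set
$$\delta=\frac{\epsilon}{16},\qquad k=\lceil48\log(2/\epsilon)\rceil,\qquad D=\lceil\log_2(800n/\delta^2)\rceil,\qquad r=\frac1{100kD}.$$

### 3.1 The basic reduction to a local problem

Let $\mathrm{Ball}(z)$ be the set of $w\in\mathcal Z$ with $\mathrm{TV}(w_x,z_x)\le r$ and $\mathrm{TV}(w_y,z_y)\le r$. The core of the algorithm is the following local statement, proved in Section 3.2.

**Theorem 3.1.** *Given $z\in\mathcal Z$, one can compute an $O(k)$-sparse distribution $\mu$ with $L(\mu,w)\le\epsilon$ for all $w\in\mathrm{Ball}(z)$. The running time is polynomial in the input size and $1/\epsilon$. The encoding length of $\mu$ has a polynomial bound that does not depend on $z$.*

> **Algorithm 1** (bounding the sum of the gaps)
>
> 1. Set $W\leftarrow\mathcal Z$.
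> 2. While $W\neq\emptyset$:
>    - pick $z\in W$ with $\mathrm{Ent}(z):=\mathrm{Ent}(z_x)+\mathrm{Ent}(z_y)$ within $r^2/4$ of its maximum over $W$;
>    - compute and store the distribution $\mu$ that Theorem 3.1 gives for $z$;
>    - set $W\leftarrow\{w\in W:L(\mu,w)\ge2\epsilon\}$.
> 3. Return the mixture of the stored distributions that minimizes $\max_wL(\cdot,w)$.

*Proof of Theorem 1.1.* Let $z,z'$ be consecutive centers. Then $z'\notin\mathrm{Ball}(z)$, and their midpoint lies in the set from which $z$ was picked. Entropy is $1$-strongly concave in the $\ell_1$ norm, so
$$\mathrm{Ent}(z)+\frac{r^2}4\ \ge\ \mathrm{Ent}\Big(\frac{z+z'}2\Big)\ \ge\ \frac{\mathrm{Ent}(z)+\mathrm{Ent}(z')}2+\frac{r^2}2 .$$
The entropy therefore drops by at least $r^2/2$ per iteration, and there are $O(r^{-2}\log n)$ iterations. Each center is found by concave maximization over an explicit polytope.

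At termination, every $w\in\mathcal Z$ has $L(\mu,w)<2\epsilon$ for some stored $\mu$. By the minimax theorem, the linear program in Step 3 returns a distribution with $\mathrm{Gap}_x+\mathrm{Gap}_y\le2\epsilon$. Its sparsity is $O(kr^{-2}\log n)=O(k^3D^2\log n)$, which is the claimed bound.

To control each gap separately, run Algorithm 1 on $(\lambda R,(1-\lambda)C)$ for every $\lambda\in\{0,\epsilon,2\epsilon,\dots,1\}$. Gaps lie in $[-1,1]$. So for *every* $\lambda\in[0,1]$, some output satisfies $\lambda\mathrm{Gap}_x+(1-\lambda)\mathrm{Gap}_y\le4\epsilon$ in the original game. By the minimax theorem, some convex combination of the outputs' gap vectors is at most $4\epsilon$ in both coordinates. By Carathéodory's theorem, three outputs suffice, and linear programming finds them. Their mixture is a $4\epsilon$-CCE because gaps are convex. Rescaling $\epsilon$ finishes the proof. ∎

### 3.2 Proof of Theorem 3.1

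Fix $z$. A *state* consists of a distribution
$$\mu=c\,f^\otimes+(\text{an explicit sum of products})$$
and a number $V$ such that $L(\mu,w)\le V$ for all $w\in\mathrm{Ball}(z)$. Here $0\le f\le z$ is a pair called the *floor*, $c$ is the *coefficient*, and $V$ is the *bound*. Each round will shrink $V$ by a constant factor, lower the floor slightly, and add $O(1)$ products. Lowering a floor costs two products, since for $0\le f'\le f$,
$$f^\otimes-(f')^\otimes=(f_x-f'_x)\otimes f_y+f'_x\otimes(f_y-f'_y).\tag{1}$$

We describe one round in Lemmas 3.2–3.5. Throughout, we fix a state with $c\ge1/2$ and $V>\epsilon$, whose floor has mass $m\ge1-(2k-1)r$. Put
$$b=m-r,\qquad\rho=1-b,\qquad\kappa=\rho/b .$$
Then $(1+\kappa)b=1$ and $0<\kappa\le1/(49D)$.

**Centering.** Adding a function of the column to $R$, or a function of the row to $C$, does not change $L$. We may therefore assume in this round that
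$$Pf_y=0\quad\text{and}\quad f_x^\top P=0,\tag{2}$$
with the entries of $P$ in $[-4,4]$. For pairs $u,u'$, write
$$Q(u)=P(u_x,u_y),\qquad[u,u']=P(u_x,u'_y)+P(u'_x,u_y).$$
Thus $Q(u+u')=Q(u)+[u,u']+Q(u')$ and $[u,u]=2Q(u)$.

**Large and small parts.** Define the polytopes
$$\mathcal B=\{\beta:0\le\beta\le f,\ \beta\text{ has mass }b\},\qquad\Omega=\{(\beta,a):\beta\in\mathcal B,\ a\ge0\text{ has mass }\rho\}.$$
Every $w\in\mathrm{Ball}(z)$ equals $\beta+a$ for some $(\beta,a)\in\Omega$. Indeed, $f\le z$ implies that each vector of the coordinatewise minimum of $w$ and $f$ sums to at least $m-r$.

The first lemma says that a large value of $|Q|$ anywhere on $\mathcal B$ gives immediate progress.

**Lemma 3.2.** *Given $\beta\in\mathcal B$, one can compute a state with floor $\beta$, coefficient at least $c(1-4r^2)$, bound $V-|Q(\beta)|/2$, and at most three more products.*

*Proof.* Let $q=f-\beta$ and $t=r/b\le2r$, and let $\sigma\in\{\pm1\}$ satisfy $\sigma Q(\beta)=|Q(\beta)|$. The pair $q-t\beta$ has mass $0$, so $(q-t\beta)^\otimes$ has zero row and column sums. By (2), $Q(q-t\beta)=(1+t)^2Q(\beta)$. Adding $c\sigma(q-t\beta)^\otimes$ to $\mu$ thus lowers $L(\mu,w)$ by at least $|Q(\beta)|/2$ for every $w$. Finally,
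$$f^\otimes+\sigma(q-t\beta)^\otimes=(1+\sigma t^2)\beta^\otimes+(1-\sigma t)(q_x\otimes\beta_y+\beta_x\otimes q_y)+(1+\sigma)q^\otimes ,$$
and all coefficients on the right are nonnegative. ∎

Next we handle the terms that involve small parts. For $v=(\beta,a)$ and $v'=(\beta',a')$ in $\Omega$, define
$$F(v,v')=R(\beta'_x+a'_x,\beta_y+a_y)+C(\beta_x+a_x,\beta'_y+a'_y)-[a,\beta']-\tfrac12[\beta,\beta'].$$
This bilinear form satisfies
$$F(v,v)=Q(\beta+a)-[a,\beta]-Q(\beta)=Q(a).\tag{3}$$
Also let
$$h(a)=\max_{p\in\mathcal B}[a,p],\qquad\Psi(v)=\max_{v'\in\Omega}F(v,v'),\qquad e(v)=\Psi(v)-\kappa h(a).$$
The functions $h$ and $\Psi$ are convex and can be evaluated by linear programming.

A *candidate* is a tuple $(v^1,v^2,\lambda,\Lambda)$ with $v^i=(\beta^i,a^i)\in\Omega$, $\lambda\in[0,1]$ and $\Lambda\in\{0,16\}$. Write $\lambda_1=\lambda$ and $\lambda_2=1-\lambda$. Its *mean* is $v=(\beta,a)=\sum_i\lambda_iv^i$, and its *Jensen gap* is
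$$J=\sum_i\lambda_ih(a^i)-h(a)\ge0.$$
The candidate is *good* if
$$\mathrm{val}:=e(v)-(1+\kappa)J-\Lambda\lambda\big(Q(a^1)-\kappa h(a^1)\big)\ \le\ 2\delta .$$

A candidate describes a way to correlate the players. Each small part $a^i$ is played against the large part that gives it the highest welfare, and $\Lambda$ controls how often $a^1_x$ meets $a^1_y$. This creates a small negative mass, which we borrow from the current floor.

**Lemma 3.3.** *Given a good candidate with mean $(\beta,a)$, one can compute a point $\beta^\star\in\mathcal B$ and a state with floor $\beta$, coefficient at least $3/4$, bound $2\delta+3|Q(\beta^\star)|+4\kappa V$, and at most nine more products.*

*Proof.* Let $p^i\in\mathcal B$ attain $h(a^i)$, and consider the signed matrix
$$\nu=(1+\kappa)\beta^\otimes+(1+\kappa)\sum_{i=1}^2\lambda_i\Big(a^i_x\otimes p^i_y+p^i_x\otimes a^i_y-\kappa(p^i)^\otimes\Big)+\Lambda\lambda\,(a^1-\kappa p^1)^\otimes .$$
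Since $(1+\kappa)b=1$ and $\kappa b=\rho$, we have $(\nu_x,\nu_y)=\beta+a$. Expand the last term and collect. As $16\kappa\le1$, only the matrices $(p^i)^\otimes$ receive negative coefficients. These coefficients are $-\theta_i$, where
$$\theta_1=\lambda_1\kappa(1+\kappa-\Lambda\kappa),\qquad\theta_2=\lambda_2\kappa(1+\kappa),\qquad\theta:=\theta_1+\theta_2\le2\kappa .$$
The welfare of $\nu$ is
$$\langle P,\nu\rangle=(1+\kappa)\big(Q(\beta)+h(a)+J\big)+\Lambda\lambda\big(Q(a^1)-\kappa h(a^1)\big)-\sum_i\theta_iQ(p^i).$$

Let $\beta^\star$ maximize $|Q|$ among $p^1$, $p^2$, and all pairs $(\beta_x,\beta'_y)$ and $(\beta'_x,\beta_y)$ with $\beta'\in\mathcal B$. These pairs lie in $\mathcal B$ and include $\beta$, and $\beta^\star$ is found by four linear programs. Take $w\in\mathrm{Ball}(z)$ and write $w=\beta'+a'$ with $v'=(\beta',a')\in\Omega$. Then
$$\begin{aligned}L(\nu,w)&=F(v,v')+[a,\beta']+\tfrac12[\beta,\beta']-\langle P,\nu\rangle\\&\le\Psi(v)+h(a)+|Q(\beta^\star)|-\langle P,\nu\rangle\\&\le\mathrm{val}+(2+\kappa+\theta)|Q(\beta^\star)|\ \le\ 2\delta+3|Q(\beta^\star)|.\end{aligned}$$

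Now set
$$\mu'=\frac{\nu+(\theta/c)\mu}{1+\theta/c}.$$
The term $(\theta/c)\mu$ supplies $\theta f^\otimes$, and each $\theta_i(f^\otimes-(p^i)^\otimes)$ is a sum of two products by (1). So $\mu'$ is a distribution. Apart from $\beta^\otimes$, its new products are these four and the five that involve $a^1$ or $a^2$. Since $\theta/c\le4\kappa$, the coefficient of $\beta^\otimes$ is at least $3/4$, and linearity of $L$ gives the stated bound. ∎

It remains to find a good candidate. If $F$ vanished on the diagonal, the minimax theorem would give a point with $\Psi\le0$. The next lemma is a substitute when it does not. Its error is the diagonal value at a point that we can name and hence exploit.

**Lemma 3.4.** *Fix $p\in\mathcal B$ and let $\Phi(v,v')=F(v,v')-\kappa[a,p]$, where $v=(\beta,a)$. In polynomial time one can find $v^1,v^2\in\Omega$ and $\lambda\in[0,1]$ such that*
$$\max_{v'\in\Omega}\Phi\big(\lambda v^1+(1-\lambda)v^2,\,v'\big)\le\delta+8\lambda\,\Phi(v^1,v^1).$$

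*Proof.* Let $S=\{v'\in\Omega:\Phi(v,v')\ge\delta\text{ for all }v\in\Omega\}$. By duality, we can optimize over this polytope with a linear program of polynomial size. If $S$ is empty, the minimax theorem gives a solution with $\lambda=0$.

Otherwise pick a vertex $u$ of $S$. While some vertex $u'$ of $S$ has $\Phi(u,u')>8\Phi(u,u)$, replace $u$ by $(u+u')/2$. The function $\Phi$ is bi-affine and positive on $S\times S$, so each replacement at least doubles $\Phi(u,u)$. This value starts at $\delta$ or more, and by (3) it is bounded by an absolute constant. The process therefore stops after $O(\log(1/\delta))$ steps. Let $v^1$ be the final point.

Consider the convex hull of the affine functions $\Phi(v^1,\cdot)-8\Phi(v^1,v^1)$ and $\Phi(v,\cdot)$, $v\in\Omega$. The first function is at most $0$ on $S$. At each point outside $S$, one of the others is below $\delta$. By the minimax theorem, a single member of the hull is at most $\delta$ on all of $\Omega$, which is the claim. We find it by a linear program in the variables $\lambda$ and $(1-\lambda)v^2$. ∎

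The following lemma is the main step. If Lemma 3.4 does not yield a good candidate, then the guess $p$ was far from attaining $h(a)$. We let an online learner make the guesses. If they all fail, then $h$ has a large Jensen gap over polynomially many points. Along a binary tree, this forces a large gap between just *two* points, and a candidate can use such a gap.

**Lemma 3.5.** *A good candidate can be found in time polynomial in $1/\epsilon$ and the encoding lengths of the game and of $f$.*

*Proof.* We examine $O(2^D)$ candidates. Assuming that none of them is good, we derive a contradiction.

*One guess.* Given $p\in\mathcal B$, let $s(a)=h(a)-[a,p]\ge0$. Apply Lemma 3.4 and examine the candidate $(v^1,v^2,\lambda,16)$. Let $v=(\beta,a)$ be its mean, $J$ its Jensen gap, and $\phi=\Phi(v^1,v^1)$. Then
$$e(v)\le\Psi(v)-\kappa[a,p]\le\delta+8\lambda\phi .$$
By (3), $Q(a^1)-\kappa h(a^1)=\phi-\kappa s(a^1)$. Also $\lambda s(a^1)\le\sum_i\lambda_is(a^i)=s(a)+J$. Hence
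$$\begin{aligned}2\delta<\mathrm{val}&\le e(v)-(1+\kappa)J-16\lambda\phi+16\kappa\big(s(a)+J\big)\\&\le e(v)-2\big(e(v)-\delta\big)+16\kappa s(a).\end{aligned}$$
We also examine $(v,v,1,0)$, whose value is $e(v)$. The two failures give
$$2\delta<e(v)<16\kappa\big(h(a)-[a,p]\big).\tag{4}$$

*Many guesses.* Make $K=2^D$ successive guesses $p_1,\dots,p_K$, obtaining means $v_i=(\beta_i,a_i)$. Let $g_i$ be the gradient of $p\mapsto[a_i,p]$, with each coordinate rounded to a nearest multiple of $\delta/8$. Then $\|g_i\|_2^2\le50n$. Choose $p_i$ to maximize
$$\sum_{j<i}\langle g_j,p\rangle-\frac{\|p\|_2^2}{2\eta}\quad\text{over }\mathcal B,\qquad\text{where }\eta=\frac{\delta}{200n}.$$
This is a convex quadratic program, and the rounding keeps its encoding length polynomial. The standard regret bound for follow-the-regularized-leader [Sha12] is $1/\eta+50n\eta K\le\delta K/2$. Rounding adds at most $\delta K/2$. With $\bar a$ the average of the $a_i$, we get
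$$\frac1K\sum_i[a_i,p_i]\ge h(\bar a)-\delta .\tag{5}$$

*The tree.* Place $v_1,\dots,v_K$ at the leaves of a complete binary tree. Label each internal node by the midpoint $v$ of its children $v',v''$, and examine $(v',v'',\frac12,0)$. Let $J$ be the Jensen gap of this candidate and $\bar e=(e(v')+e(v''))/2$. The candidate is not good and $\Psi$ is convex, so
$$(1+\kappa)J<e(v)\le\bar e+\kappa J .$$
Therefore $J<\bar e$ and $e(v)\le(1+\kappa)\bar e$.

Let $E$ be the average of $e$ over the leaves; by (4), $E>2\delta$. The average of $e$ on any level is at most $(1+\kappa)^DE\le2E$, and so is the average of $J$. Summed over the $D$ internal levels, the averages of $J$ telescope:
$$\frac1K\sum_ih(a_i)-h(\bar a)\le2DE .$$
Averaging (4) over the leaves and using (5), we conclude that
$$E<16\kappa(2DE+\delta)\le48\kappa DE<E,$$
a contradiction. ∎

*Proof of Theorem 3.1.* Any nonnegative pair whose mass is a positive multiple of $r$ can be lowered to a pair with entries in $(r/n)\mathbb Z$ and mass exactly $r$ less. Lower $z$ in this way to get the first floor $f$. Start with $\mu=(1-r)^{-2}f^\otimes$ and $V=2$.

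While $V>\epsilon$, find a good candidate by Lemma 3.5, and let $\beta^\star$ be as in Lemma 3.3.

- If $|Q(\beta^\star)|\le V/24$, move to the state of Lemma 3.3. Its bound is at most $V/8+V/8+4\kappa V\le V/2$.
- Otherwise apply Lemma 3.2 to the current state and $\beta^\star$. The new bound is at most $V-V/48$.

In either case, replace $V$ by $\frac{47}{48}V$ and lower the new floor to the grid $(r/n)\mathbb Z$ using (1).

There are at most $k$ rounds, and each adds at most $11$ products. In round $j$ the floor has mass $1-(2j-1)r$. The coefficient is always at least $\frac34(1-4r^2)^k\ge\frac12$. So the standing assumptions hold in every round.

Finally, the search in a round depends only on the game and on a floor that lies on a fixed grid. Earlier products are merely rescaled, and the encoding length of $c$ grows additively. All numbers therefore have polynomial length, independently of $z$. ∎

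## 4 Hardness for constant sparsity

We now prove Theorems 1.2 and 1.3. The notation of Section 3 is no longer in force. Fix $T\ge2$ and a polymatrix game as in Lemma 2.2, with $N\ge2$. Set
$$\Gamma=8+2\log(2T),\qquad H=\lceil4\Gamma/\gamma^2\rceil .$$
We first build a game with $H$ stages and then put it in normal form.

### 4.1 The forecasting game

Number the edges at each vertex $v$ as $e(v,1),e(v,2),e(v,3)$, and call these numbers *ports*.

**Plans and forecasts.** A *history* is a sequence $g=((a_1,b_1),(a_2,b_2),\dots)$ of pairs of bits, and $g_{<j}$ is its prefix of length $j-1$. A *rule* for stage $h$ maps histories of length $h-1$ to bits. A *plan* is a sequence of rules for stages $1,\dots,H$. There are at most $S=2^{4^H}$ plans. We denote plans of Player $x$ by $A$ and plans of Player $y$ by $B$.

For a distribution $p$ over plans of Player $x$ and a history $g$ of length $h-1$, the *forecast* of $p$ at $g$ is
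$$p[g]=\Pr_{A\sim p}\big[A_h(g)=1\ \big|\ A_j(g_{<j})=a_j\text{ for all }j<h\big],$$
or $0$ if the condition has probability zero. It depends only on the marginal of $p$ on $A_{\le h}$. Forecasts about Player $y$ are defined in the same way, with $b_j$ in place of $a_j$.

**Moves and beliefs.** Let $D=2HS$. A *move* at stage $h$ is a table. For every port sequence in $[3]^h$ and every sequence of $h-1$ earlier rules of the opponent, it lists a distribution over the opponent's rule at stage $h$. All its probabilities must be positive multiples of $1/D$. Moves $Y=(Y_1,\dots,Y_H)$ of Player $y$ and ports $k=(k_1,\dots,k_H)$ define the *belief*
$$q_{Y,k}(A)=\prod_{h=1}^HY_h(A_h\mid A_{<h},k_{\le h}).$$
Its forecasts at stage $h$ depend only on $Y_{\le h}$ and $k_{\le h}$.

**Play.** At stage $h$, an edge $e_h=(u_h,v_h)$ is drawn uniformly and independently of the past. Player $x$ sees $u_h$ and picks a move $X_h$. Player $y$ sees $v_h$ and picks a move $Y_h$. Neither sees anything else. Let $k_h$ be the port of $e_h$ at $v_h$.

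The plan of Player $y$ is not chosen freely. It is the myopic best response of $v_h$ to the forecasts on its three edges:
$$B_h(g)=\operatorname*{argmax}_{b\in\{0,1\}}\ \sum_{j=1}^3c_{e(v_h,j)}\big(q_{Y,(k_{<h},j)}[g],\,b\big),\tag{6}$$
with ties broken toward $0$. The belief and the plan $A$ of Player $x$ are defined symmetrically. Player $y$ suffers the loss $-\log q_{Y,k}(A)$, and Player $x$ suffers the symmetric loss on $B$. Losses lie in $[0,\ell_{\max}]$, where $\ell_{\max}=\lceil H\log D\rceil$.

**Strategies.** A *strategy* of Player $x$ is a law $\sigma$ of $(u_1,X_1,\dots,u_H,X_H)$ under which each $u_h$ is uniform given everything before it. It is *deterministic* if each $X_h$ is a function of $u_{\le h}$. Strategies $\tau$ of Player $y$ are analogous. The expected loss of Player $y$ is
$$\ell_y(\sigma,\tau)=(N/3)^H\sum_{e,X,Y}\sigma(u,X)\,\tau(v,Y)\,\log\frac1{q_{Y,k}(A)},\tag{7}$$
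where $e=(e_1,\dots,e_H)$. The expected loss $\ell_x$ is defined likewise.

Let $p^\sigma_e$ be the law of $A$ given $e$. Its marginal on $A_{\le h}$ depends only on $e_{<h}$ and $u_h$. Given $e$, the plan $A$ is independent of $Y$. Therefore
$$\ell_y(\sigma,\tau)=\mathbb E\,\mathrm{Ent}(p^\sigma_e)+\mathcal K_y(\sigma,\tau),\qquad\mathcal K_y(\sigma,\tau):=\mathbb E\,\mathrm{KL}(p^\sigma_e\,\|\,q_{Y,k}).\tag{8}$$
The entropy term does not depend on $\tau$. We define $p^\tau_e$ and $\mathcal K_x$ symmetrically.

The first lemma shows that one deviation is nearly optimal against $T$ opponents at once.

**Lemma 4.1.** *For any strategies $\sigma_1,\dots,\sigma_T$, there is a deterministic strategy $\tau^\star$ with $\mathcal K_y(\sigma_t,\tau^\star)\le\log(2T)$ for all $t$. The same holds with the players exchanged.*

*Proof.* Let $\bar p_e=\frac1T\sum_tp^{\sigma_t}_e$. Under $\bar p_e$, the law of $A_h$ given $A_{<h}$ depends only on $e_{\le h}$, which is determined by $v_{\le h}$ and $k_{\le h}$. Having seen $v_{\le h}$, Player $y$ enters these conditional laws in the table $Y_h$, using arbitrary laws on null events.

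To round a law $(\pi_i)$, use the numbers $(\lfloor(D-S)\pi_i\rfloor+1)/D$. They sum to at most $1$, and we add the remainder to one entry. Each is at least $(1-\frac1{2H})\pi_i$. The resulting belief satisfies $q_{Y,k}\ge\bar p_e/2\ge p_e^{\sigma_t}/(2T)$ pointwise. ∎

The second lemma shows that accurate beliefs reveal an equilibrium of the polymatrix game. Fix $\sigma$ and $\tau$. Each stage $h$, edge sequence $e_{<h}$ and history $g$ of length $h-1$ define a *stage profile* $\xi$. For $u\in V_x$, set $\xi_u=p^\sigma_e[g]$, where $e$ is any extension of $e_{<h}$ with $u_h=u$. For $v\in V_y$, define $\xi_v$ from $p^\tau_e$ in the same way. There are at most $H(12N)^H$ stage profiles.

**Lemma 4.2.** *If $\mathcal K_x(\sigma,\tau)+\mathcal K_y(\sigma,\tau)\le\Gamma$, then some stage profile has $\mathrm{reg}(\xi)\le\gamma$.*

*Proof.* Play the forecasting game and run the two plans against each other, so that $a_h=A_h(g_{<h})$ and $b_h=B_h(g_{<h})$. Let $\xi^h$ be the stage profile of $(h,e_{<h},g_{<h})$. Let $\varphi_h=q_{Y,k}[g_{<h}]$ be Player $y$'s forecast of $a_h$.

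Condition on $e$ and $Y$, which fixes $B$. Then $A\sim p^\sigma_e$, and $(a_1,\dots,a_H)$ is a function of $A$. If $A$ is drawn from any law $p$, the probability that $a_h=1$ given $a_{<h}$ is $p[g_{<h}]$. Data processing, the chain rule and Pinsker's inequality thus give, after averaging over $e$ and $Y$,
$$2\sum_{h=1}^H\mathbb E\big(\xi^h_{u_h}-\varphi_h\big)^2\le\mathcal K_y .\tag{9}$$

Fix $h$, and let $b^\star$ be a best response of $v_h$ to $\xi^h$. We use three facts.

1. The edge $e_h$ is uniform and independent of $(e_{<h},g_{<h})$, since the latter is determined by the first $h-1$ stages.
2. We have $\mathbb E[b_h\mid e_{\le h},g_{<h}]=\xi^h_{v_h}$. Indeed, $A_{\le h}$ and $B_{\le h}$ are independent given $e_{\le h}$, and fixing $g_{<h}$ imposes one condition on $A$ and a separate one on $B$.
3. Given the first $h-1$ stages, $v_h$ and $Y_h$, the bits $b_h$ and $b^\star$ are determined and the port $k_h$ is uniform. So (6) gives $\mathbb E[c_{e_h}(\varphi_h,b^\star)-c_{e_h}(\varphi_h,b_h)]\le0$.

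By the first two facts, the expected contribution of $V_y$ to $\mathrm{reg}(\xi^h)$ equals
$$\mathbb E\big[c_{e_h}(\xi^h_{u_h},b^\star)-c_{e_h}(\xi^h_{u_h},b_h)\big].$$
Each $c_e$ is $1$-Lipschitz in its first argument, so by the third fact this is at most $2\,\mathbb E|\xi^h_{u_h}-\varphi_h|$. By (9) and Cauchy–Schwarz, its average over $h$ is at most $\sqrt{2\mathcal K_y/H}$. Adding the symmetric bound for $V_x$,
$$\frac1H\sum_h\mathbb E\,\mathrm{reg}(\xi^h)\le\sqrt{2\mathcal K_x/H}+\sqrt{2\mathcal K_y/H}\le2\sqrt{\Gamma/H}\le\gamma .\qquad∎$$

### 4.2 The normal-form game

The forecasting game has exponentially many deterministic strategies. We therefore let each player sample its own vertices and specify moves for those only. A side game will make the samples nearly uniform on average over the components of the mixture. A single component may still be biased, and to dilute that bias each action carries many vertices per stage.

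Let $K$ be the number of move sequences $(X_1,\dots,X_H)$, which does not depend on $N$. Set
$$s=\lceil H\ell_{\max}^2\log(2TK)\rceil,\qquad M=N^{Hs},\qquad W=2(\ell_{\max}+1)M .$$
An action of Player $x$ has three parts:

- a *type* $\theta=(\theta_{h,i})\in V_x^{H\times s}$;
- a *policy*, which assigns a move for stage $h$ to each index sequence in $[s]^h$, for every $h\le H$;
- a *guess* of the opponent's type.

Actions of Player $y$ are analogous. Each player has $M$ types.

A mixed strategy $x$ induces a law $\pi(x)$ of $(u_1,X_1,\dots,u_H,X_H)$ as follows. Draw an action from $x$ and independent uniform indices $i_1,\dots,i_H\in[s]$. Set $u_h=\theta_{h,i_h}$, and let $X_h$ be the move that the policy assigns to $i_{\le h}$. The map $\pi$ is linear. Every deterministic strategy $\sigma$ equals $\pi(x)$ for some $x$ with a uniform type and any prescribed guess: assign to $i_{\le h}$ the move that $\sigma$ makes on $(\theta_{1,i_1},\dots,\theta_{h,i_h})$.

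Use (7) to define $\ell_x$ and $\ell_y$ on arbitrary nonnegative measures. In the game $\mathcal G$, the payoffs are
$$-\ell_x(\pi(x),\pi(y))\quad\text{and}\quad-\ell_y(\pi(x),\pi(y)),$$
and in addition a player whose guess is correct receives $W$ from the other. These payoffs are bilinear, so $\mathcal G$ is a bimatrix game. We normalize it at the end.

The law $\pi(x)$ need not be a strategy, but it is close to one if no type is too likely.

**Lemma 4.3.** *Suppose that every type has probability at most $\varrho/M$ under $x$. Let $\sigma$ be the strategy that draws each $X_h$ from its conditional law under $\pi(x)$ given $(u_{\le h},X_{<h})$, using a fixed move on null events. Then*
$$\mathrm{TV}(\pi(x),\sigma)\le\sqrt{H\log(\varrho K)/(2s)} .$$

*Proof.* Write $\theta_h=(\theta_{h,1},\dots,\theta_{h,s})$. We have $\mathrm{Ent}(\theta)\ge Hs\log N-\log\varrho$, and each $\theta_h$ has entropy at most $s\log N$. The chain rule gives $\mathrm{Ent}(\theta_h\mid\theta_{<h})\ge s\log N-\log\varrho$. The index $i_h$ is independent of $(\theta,i_{<h},X_{<h})$, and $i_{<h}$ is independent of $\theta$. Hence
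$$\begin{aligned}\mathrm{Ent}(u_h\mid u_{<h},X_{<h})&\ge\frac1s\sum_{i=1}^s\mathrm{Ent}(\theta_{h,i}\mid\theta_{<h},i_{<h},X_{<h})\\&\ge\frac{\mathrm{Ent}(\theta_h\mid\theta_{<h})-\log K}s\ \ge\ \log N-\frac{\log(\varrho K)}s .\end{aligned}$$
It follows that
$$\mathrm{KL}(\pi(x)\|\sigma)=\sum_h\big(\log N-\mathrm{Ent}(u_h\mid u_{<h},X_{<h})\big)\le\frac{H\log(\varrho K)}s,$$
and Pinsker's inequality finishes the proof. ∎

The factor $(N/3)^H$ in (7) is large, so closeness in total variation does not make the losses close. But losses are nonnegative, and this gives the two one-sided bounds that we need.

**Lemma 4.4.** *Let $\sigma,\tau$ be strategies, and let $\pi,\pi'$ be laws with $\mathrm{TV}(\pi,\sigma)=\eta$ and $\mathrm{TV}(\pi',\tau)=\eta'$. For $\ell\in\{\ell_x,\ell_y\}$,*
$$\ell(\pi,\pi')\ge\ell(\sigma,\tau)-\ell_{\max}(\eta+\eta'),\qquad\ell(\pi,\tau)\le\ell(\sigma,\tau)+\ell_{\max}\eta ,$$
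*and the second bound also holds with the players exchanged.*

*Proof.* Let $\omega$ be a nonnegative measure. Since the graph is regular and $\tau$ has a uniform vertex sequence, (7) shows that $\ell(\omega,\tau)$ is at most $\ell_{\max}$ times the mass of $\omega$. The same holds for $\ell(\sigma,\omega)$. Moreover, $\ell$ is bilinear and monotone on nonnegative measures.

Let $\sigma_0=\min(\pi,\sigma)$ and $\tau_0=\min(\pi',\tau)$ pointwise. Then
$$\ell(\pi,\pi')\ge\ell(\sigma_0,\tau_0)\ge\ell(\sigma,\tau)-\ell(\sigma-\sigma_0,\tau)-\ell(\sigma,\tau-\tau_0),$$
$$\ell(\pi,\tau)\le\ell(\sigma,\tau)+\ell(\pi-\sigma_0,\tau).$$
The measures $\sigma-\sigma_0$ and $\pi-\sigma_0$ have mass $\eta$, and $\tau-\tau_0$ has mass $\eta'$. ∎

### 4.3 Proof of Theorems 1.2 and 1.3

**Soundness.** Let $\sum_{t=1}^T\alpha_t\,x_t\otimes y_t$ be a $1$-CCE of the unnormalized game $\mathcal G$. We may assume that all $\alpha_t$ are positive. Write $\pi_t=\pi(x_t)$ and $\pi'_t=\pi(y_t)$. Let $m_x,m_y\ge1/M$ be the largest probabilities of a type under the two marginals.

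Take any deterministic strategies $\sigma,\tau$. Let each player deviate to the mixed strategy that has a uniform type, induces its deterministic strategy, and guesses the opponent's likeliest type. Add the two CCE inequalities. The side payments cancel in the equilibrium payoffs, so
$$W\Big(m_x+m_y-\frac2M\Big)+\sum_t\alpha_t(\ell_x+\ell_y)(\pi_t,\pi'_t)\le2+\sum_t\alpha_t\big(\ell_x(\sigma,\pi'_t)+\ell_y(\pi_t,\tau)\big).\tag{10}$$

The right side is at most $2+2\ell_{\max}$, and losses are nonnegative. By the choice of $W$, we get $m_x,m_y\le2/M$. Lemma 4.3 therefore applies to $x_t$ and $y_t$ with $\varrho=2/\alpha_t$. It gives strategies $\sigma_t,\tau_t$ at distances $\eta_t,\eta'_t$ from $\pi_t,\pi'_t$. By concavity of the square root and $\sum_t\alpha_t\log(1/\alpha_t)\le\log T$,
$$\sum_t\alpha_t\eta_t\le\sqrt{H\log(2TK)/(2s)}\le1/\ell_{\max},$$
and the same holds for the $\eta'_t$.

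Now use (10) with the strategies $\sigma^\star,\tau^\star$ that Lemma 4.1 gives for $(\tau_t)_t$ and $(\sigma_t)_t$, and drop the first term. Replace $\pi_t,\pi'_t$ by $\sigma_t,\tau_t$. By Lemma 4.4, this costs at most $4$ on the left and $2$ on the right. The entropy terms of (8) then cancel, leaving
$$\sum_t\alpha_t(\mathcal K_x+\mathcal K_y)(\sigma_t,\tau_t)\le8+\sum_t\alpha_t\big(\mathcal K_x(\sigma^\star,\tau_t)+\mathcal K_y(\sigma_t,\tau^\star)\big)\le\Gamma .$$
By Lemma 4.2, some stage profile of some pair $(\sigma_t,\tau_t)$ has $\mathrm{reg}(\xi)\le\gamma$. We find it by computing and testing all stage profiles.

**Size and precision.** Each player has $n$ actions, where $M^2\le n\le M^2K^{s^H}$. Since $H=O(\log T)$, each of $S$, $\log K$ and $s^H$ is at most $2^{\mathrm{poly}(T)}$. Hence
$$\log n\le2^{\mathrm{poly}(T)}\log N .\tag{11}$$
Payoffs have absolute value at most $W+N^H\ell_{\max}\le5\ell_{\max}M$. Approximate each by a rational number to within $1/4$, so that a $\frac12$-CCE of the rounded game is a $1$-CCE of $\mathcal G$. Then divide by $12\ell_{\max}M$ and add $1/2$, which brings the payoffs into $[0,1]$. As $M\ge2^s\ge24\ell_{\max}$, we have $n\ge24\ell_{\max}M$.

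Thus any $T$-sparse $(1/n)$-CCE of the normalized game solves the problem of Lemma 2.2. The game is built in time $\mathrm{poly}(n)$. Decoding takes time polynomial in $n$ and the length of the given equilibrium.

**Conclusion.** Duplicating actions increases $n$ harmlessly, since merging the copies preserves sparsity and both gaps.

For constant $T$, the reduction is polynomial by (11). Duplicating until there are $n^{\lceil1/c\rceil}$ actions gives the hardness in Theorem 1.2; the case $T=1$ follows from $T=2$. The problem is in PPAD because a Nash equilibrium is a solution [Pap94].

For Theorem 1.3, take $T=\lfloor(\log\log N)^{2c}\rfloor$, with $c$ small enough that (11) gives $\log n\le(\log N)^2$ for large $N$. Duplicate until there are $n'=\lceil\exp((\log N)^{2/b})\rceil$ actions. Then $\exp(-(\log n')^b)\le1/n$, and $(\log\log n')^c\le T$ for large $N$. A running time that is quasipolynomial in $n'$ is quasipolynomial in $N$. ∎

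## 5 Future research

Unless PPAD has quasipolynomial-time algorithms, the least sparsity attainable efficiently at inverse-polynomial accuracy lies between $(\log\log n)^{\Omega(1)}$ and $O(\log^6n)$. We do not know which end is closer to the truth. We also do not know whether *exact* CCE of sparsity $\mathrm{polylog}(n)$ can be computed efficiently. The weights in Theorem 1.1 can vary over many scales, and it remains open whether uniform mixtures, which correspond to unweighted regret, can be equally sparse. Finally, our algorithm uses the geometry of the simplex, and it would be interesting to extend it to extensive-form games.

## References

[AFPS22] I. Anagnostides, G. Farina, I. Panageas, T. Sandholm. Optimistic mirror descent either converges to Nash or to strong coarse correlated equilibria in bimatrix games. *NeurIPS*, 2022.

[AKS24a] I. Anagnostides, A. Kalavasis, T. Sandholm. Barriers to welfare maximization with no-regret learning. arXiv preprint, November 2024.

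[AKS24b] I. Anagnostides, A. Kalavasis, T. Sandholm. Computational lower bounds for regret minimization in normal-form games. arXiv:2411.01721, 2024.

[AKSZ24] I. Anagnostides, A. Kalavasis, T. Sandholm, M. Zampetakis. On the complexity of computing sparse equilibria and lower bounds for no-regret learning in games. *ITCS*, 2024.

[BPR16] Y. Babichenko, C. Papadimitriou, A. Rubinstein. Can almost everybody be almost happy? *ITCS*, 2016.

[CDF+26] F. Chen, C. Daskalakis, G. Farina, N. Golowich, C. Platanos. On the computation of sparse equilibria in normal-form games. arXiv:2612.12219, 2026.

[DFG21] C. Daskalakis, M. Fishelson, N. Golowich. Near-optimal no-regret learning in general games. *NeurIPS*, 2021.

[DFHM26] A. Deligkas, J. Fearnley, A. Hollender, T. Melissourgos. Fisher markets with approximately optimal bundles and the need for a PCP theorem for PPAD. arXiv:2604.27276, 2026.

[DGP09] C. Daskalakis, P. Goldberg, C. Papadimitriou. The complexity of computing a Nash equilibrium. *SIAM Journal on Computing*, 2009.

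[FGK23] D. Foster, N. Golowich, S. Kakade. Hardness of independent learning and sparse equilibrium computation in Markov games. *ICML*, 2023.

[KL93] E. Kalai, E. Lehrer. Rational learning leads to Nash equilibrium. *Econometrica*, 1993.

[LS05] M. Littman, P. Stone. A polynomial-time Nash equilibrium algorithm for repeated games. *Decision Support Systems*, 2005.

[Mos14] D. Moshkovitz. Parallel repetition from fortification. *FOCS*, 2014.

[Ope26] OpenAI. The PCP-for-PPAD conjecture: a quasilinear reduction. Preprint, github.com/openai/math, September 2026.

[Pap94] C. Papadimitriou. On the complexity of the parity argument and other inefficient proofs of existence. *Journal of Computer and System Sciences*, 1994.

[PR24] B. Peng, A. Rubinstein. The complexity of approximate (coarse) correlated equilibrium for incomplete information games. *COLT*, 2024.

[Sha12] S. Shalev-Shwartz. Online learning and online convex optimization. *Foundations and Trends in Machine Learning*, 2012.

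[TZ26] Y. Tao, W. Zheng. Optimal alternating regret for online learning and games. arXiv:2608.24731, 2026.
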